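\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{e}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\Bot}{bot}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\HH}{\mathbb H}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
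\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\begin{document}
\title{Betti numbers and degrees of syzygies in long free resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 13D02; Secondary: 13A35, 13D05, 13H15}
\keywords{Projective dimension, Betti numbers, regularity, syzygy theorem, Frobenius functor, supernatural vector bundles}

\begin{abstract}
Let $M$ be a finitely generated graded module of finite projective dimension $n\ge1$ over a standard graded algebra, generated in non-negative degrees, and let $\beta$ be the sum of its Betti numbers. The syzygy theorem of Evans and Griffith bounds $n$ by roughly $\sqrt\beta$, and examples of Bruns show that nothing better is true in general.

We show that such examples require almost exponentially large degrees. For an absolute constant $\gamma$,
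\[
n\le \gamma\,(\log\beta)^2\,\log\bigl(\beta\,(\reg M+1)\bigr).
\]
There is no hypothesis on the codimension of $M$, the number of variables, or the field. In particular, the least regularity of a module with projective dimension $n$ and $\beta\le 2n^2$ is $\exp(n^{1+o(1)})$. The proof estimates lengths of homology under the Frobenius functor, and shows that elementary divisors must grow exponentially along a complex of small rank that is exact on the punctured spectrum.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a standard graded algebra over a field and let $M$ be a finitely generated graded $R$-module with a finite minimal free resolution
\[
G_\bullet:\quad 0\longrightarrow G_n\overset{\phi_n}\longrightarrow\cdots\longrightarrow G_1\overset{\phi_1}\longrightarrow G_0,\qquad n=\pd_RM\ge1 .
\]
Write $\beta_j=\rk G_j$ and $\beta=\sum_j\beta_j$, and normalize $M$ to be generated in non-negative degrees. We are interested in conditions on the syzygies of $M$ that force the resolution to stop early. Our starting point is a theorem of Aberbach and Sarkar \cite{AS}, which addresses a question of De Stefani, Huneke and N\'u\~nez-Betancourt \cite{DHN}. Over a $d$-dimensional local ring of characteristic $p$, the minimal resolution of a finite length module stops if its Frobenius pullbacks have asymptotically negligible homology at $d+1$ consecutive spots. We use Frobenius pullbacks of such stretches of a complex quantitatively, in order to study the following question.

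\begin{question}\label{q1}
How long can a minimal free resolution be if its Betti numbers and the degrees of its syzygies are both small?
\end{question}

If degrees are ignored, the answer is classical. Over a polynomial ring, the syzygy theorem of Evans and Griffith \cite{EG} gives $\beta_j\ge 2j+1$ for $j\le n-2$. Bruns \cite{Br} constructed modules with Betti numbers $1,3,5,\ldots,2n-3,n,1$. So $\beta$ can be as small as about $n^2$. For this reason the Buchsbaum--Eisenbud--Horrocks conjecture, and the total rank theorem of Walker and VandeBogert--Walker \cite{W,VW}, are stated in terms of the codimension of $M$ in place of $n$; see the survey \cite{BG}. They say essentially nothing about Bruns's modules, which have codimension two. This leads to a second question.

\begin{question}\label{q2}
How large must the degrees be in a resolution whose Betti numbers are close to those allowed by the syzygy theorem?
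\end{question}

Exponential lower bounds for $\beta$ in terms of $n$ are known over polynomial rings for linear resolutions, by Herzog and K\"uhl \cite{HK}, and for multigraded modules, by Brun and R\"omer \cite{BR}. Boij--S\"oderberg theory \cite{BS,ES} gives strong lower bounds when the regularity is small, as shown by Erman \cite{E1,E2} and by Boocher and Wigglesworth \cite{BW}. These arguments estimate pure diagrams, and they lose their force already when the regularity is a fixed power of $n$. Indeed, the Herzog--K\"uhl formula applied to the real degree sequence $\sin^2(j\pi/2n)$ gives the ranks $1,2,\ldots,2,1$. As far as we know, no superpolynomial bound for $\beta$ was available for modules whose regularity is polynomial in $n$.

We answer Question~\ref{q1} with an inequality that holds for every $M$. There is an absolute constant $\gamma$ such that
\[
\pd_RM\le \gamma\,(\log\beta)^2\,\log\bigl(\beta\,(\reg M+1)\bigr).
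\]
A similar inequality holds for every segment of the resolution. See Corollaries~\ref{main} and~\ref{regularity}. In particular
\[
\beta\,(\reg M+1)\ge\exp\bigl((n/\gamma)^{1/3}\bigr).
\]

For Question~\ref{q2} the answer is close to sharp. If $\beta\le 2n^2$ and $n$ is large, then $\log\reg M$ is at least a constant times $n/(\log n)^2$. On the other hand, Proposition~\ref{example} gives such modules with $\log\reg M\le n\log n$. Theorem~\ref{graded} says more about where the large degrees occur. Apart from the first few maps, \emph{each} map $\phi_i$ must have an entry whose degree is exponential in $(n-i)/(\log\beta)^2$, up to a factor of $\beta$. A version without a grading, in terms of multiplicities of ideals of minors, is given in Corollary~\ref{local}. We do not know whether the powers of the logarithms are optimal (see Question~\ref{q3}), and we do not obtain a bound for one prescribed Betti number.

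The proofs rest on Theorem~\ref{key}, a lower bound for the ranks of a complex in characteristic $p$. Several of its ingredients have a history. Testing a free complex against a supernatural vector bundle is the method of Eisenbud and Schreyer \cite{ES}, developed further in \cite{EE}. Iyengar, Ma and Walker \cite{IMW} used Frobenius to carry that theory over to singular graded rings. Comparing Frobenius pullbacks with local cohomology goes back to the proofs of the intersection theorems \cite{PS,Ro}. Our choice of roots for the bundle exploits the growth of Chebyshev polynomials near an endpoint, as do the bounds of Borwein, Erd\'elyi and K\'os \cite{BEK} for zeros of polynomials with small coefficients. To bring these tools to bear on a resolution whose degrees are unbalanced, we measure its maps by valuations and choose the Noether normalization accordingly.

\section{Brief background on valuations and supernatural bundles}\label{background}

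All rings are commutative and Noetherian, and all free modules are finitely generated. We write $\lambda$ for length, $\mult(I)$ for Hilbert--Samuel multiplicity, and $I_r(\phi)$ for the ideal of $r\times r$ minors of a matrix $\phi$. Logarithms are natural unless a base is indicated.

Throughout the paper, $(A,\mm)$ denotes a complete local domain of characteristic $p>0$ and dimension $d\ge3$, with algebraically closed residue field $K$. For $q=p^e$, the Frobenius functor $F^e$ replaces each matrix $\phi$ in a free complex by the matrix $\phi^{[q]}$ of $q$th powers of its entries. Similarly, $z^q$ is the vector of $q$th powers of the coordinates of $z$.

Let $\cV$ be the set of valuations $v$ of the fraction field of $A$, with value group $\mathbb Z$, whose valuation ring dominates $A$. We always write $V$ for the ring of $v$. An element $g\in A$ lies in the integral closure $\overline I$ if and only if $v(g)\ge v(I)$ for all $v\in\cV$ \cite[Theorem 6.8.3]{HS}. By a theorem of Rees, for each ideal $I$ there is an integer $b_0$ with $\overline{I^{j+b_0}}\subseteq I^j$ for all $j$ \cite[Theorem 9.1.2]{HS}.

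\begin{definition}
A gauge is a function $\sigma:\cV\to\mathbb R$ such that $\sigma(v)/v(\mm)$ is bounded above and below by positive constants. For an integer $t\ge1$ set
\[
\fa_t(\sigma)=\{g\in A: v(g)\ge t\sigma(v)\text{ for all }v\in\cV\}.
\]
The volume of $\sigma$ is
\[
\vol(\sigma)=\lim_{t\to\infty}\frac{d!\,\lambda(A/\fa_t(\sigma))}{t^d}=\lim_{t\to\infty}\frac{\mult(\fa_t(\sigma))}{t^d}.
\]
\end{definition}

The ideals $\fa_t(\sigma)$ are $\mm$-primary and satisfy $\fa_t(\sigma)\fa_{t'}(\sigma)\subseteq\fa_{t+t'}(\sigma)$. For any such family in $A$, the two limits exist and agree by Cutkosky's theorem \cite[Theorem 6.5]{Cu}. The following properties are immediate from the definition.
\begin{itemize}
\item If $\tau\le\sigma$, then $\vol(\tau)\le\vol(\sigma)$.
\item For a positive integer $j$, $\vol(\sigma/j)=j^{-d}\vol(\sigma)$.
\item We have $\vol(\max(\sigma,\tau))\le\vol(\sigma)+\vol(\tau)$, because the ideals of the maximum are $\fa_t(\sigma)\cap\fa_t(\tau)$.
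\item If $I$ is $\mm$-primary, the gauge $v\mapsto v(I)$ has volume $\mult(I)$.
\end{itemize}
In particular, every gauge has positive volume.

For a matrix $\phi$ over $A$ of rank $r\ge1$, put
\[
\sigma_\phi(v)=v(I_r(\phi))-v(I_{r-1}(\phi)),
\]
and put $\sigma_\phi=0$ if $\phi=0$. Thus $\sigma_\phi(v)$ is the largest value of a nonzero entry in the Smith normal form of $\phi$ over $V$. It is also the value of the annihilator of the torsion submodule of $\coker(\phi\otimes V)$. If $r\ge1$, the entries of $\phi$ lie in $\mm$, and $I_r(\phi)$ is $\mm$-primary, then $v(\mm)\le\sigma_\phi(v)\le v(I_r(\phi))$. In this case $\sigma_\phi$ is a gauge.

\begin{lemma}\label{cramer}\
\begin{enumerate}
\item Let $\phi$ be a matrix over any ring with $I_{r+1}(\phi)=0$, where $r\ge1$, and let $\Delta$ be an $r\times r$ minor of $\phi$. Then $\phi\psi\phi=\Delta\phi$ for a matrix $\psi$ with entries in $I_{r-1}(\phi)$.
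\item Let $\phi$ be a matrix over $A$ and let $v\in\cV$. If $\phi\psi\phi=g\phi$ for some $g\in V$ and some matrix $\psi$ over $V$, then $v(g)\ge\sigma_\phi(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take for $\psi$ the adjugate of the submatrix defining $\Delta$, extended by zeros. Each entry of $\Delta\phi-\phi\psi\phi$ is zero or, up to sign, a minor of size $r+1$.

(2) Put $\phi$ in Smith normal form. For a nonzero diagonal entry $\delta$ the equation gives $g\delta\in\delta^2V$, so $g\in\delta V$.
\end{proof}

We will use the following theorem of Eisenbud and Schreyer \cite[Theorem 0.4 and Section 6]{ES}. Let $w_1>\cdots>w_{d-1}$ be integers, and set $w_0=\infty$ and $w_d=-\infty$. Then there is a vector bundle $\cE$ on $\mathbb P^{d-1}_K$, of some rank $\rho\ge1$, such that
\[
\chi(j):=\chi(\cE(j))=\frac{\rho}{(d-1)!}\prod_{i=1}^{d-1}(j-w_i),
\]
and $H^s(\cE(j))=0$ unless $w_{s+1}<j<w_s$. Such a bundle is called \emph{supernatural}, with roots $w_1,\ldots,w_{d-1}$.

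\begin{lemma}\label{test}
Let $\cE$ be supernatural with $w_1=0$ and $w_{d-1}=-W$, where $W>d$. Let $T=K[[y_1,\ldots,y_d]]$, with maximal ideal $\nn$, and let $N$ be the completion of the graded module $\bigoplus_jH^0(\cE(j))$. The following are true.
\begin{enumerate}
\item $\sum_{s<d}\lambda(H^s_\nn(N))=\sum_{j=-W}^0|\chi(j)|$.
\item If $\zeta\in H^d_\nn(T)$ is killed by $\nn^{W-d}$, then for every $u\in N$ we have $\zeta\otimes u=0$ in $H^d_\nn(T)\otimes_TN=H^d_\nn(N)$.
\item There is a $T$-linear map $\epsilon:N\to\nn^WT^\rho$ with the following property. For every nonzero $g\in T$ of order $o$ and every $h\ge0$, the image of $g\,\epsilon(N)$ in $(T/\nn^{W+h})^\rho$ has length at least $\sum_{0<j<h-o}\chi(j)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $H^0_\nn(N)=H^1_\nn(N)=0$, and $H^{s+1}_\nn(N)=\bigoplus_jH^s(\cE(j))$ for $s\ge1$. This gives (1).

The socle of $H^d_\nn(T)$ has degree $-d$. So the homogeneous components of the element $\zeta$ in (2) have degrees greater than $-W$. The module $N$ is generated in positive degrees, and $H^d_\nn(N)$ vanishes in degrees at least $-W$. This gives (2).

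For $1\le s\le d-1$, the space $H^s(\cE^*(W-s))$ is dual to $H^{d-1-s}(\cE(s-W-d))$, which is zero. Thus $\cE^*$ is $W$-regular, and $\cE^*(W)$ is globally generated. Choose $\rho$ sections that are independent at the generic point. They give an injection $\cE\to\cO(W)^\rho$, and hence an injection $\epsilon$ that raises degrees by $W$. If $u$ is a nonzero element of $\bigoplus_{0<j<h-o}H^0(\cE(j))$, then $g\,\epsilon(u)$ has order less than $W+h$. This gives (3).
\end{proof}

\section{Ranks of complexes and the Frobenius functor}\label{frobenius}

The aim of this section is Theorem~\ref{key}. Roughly, it concerns a homology class that is about as hard to annihilate as all the homology in the next $d$ spots, and it says that one of those spots must have large rank. We begin with two lemmas on local cohomology.

Let $X_\bullet$ be a complex of modules over a $d$-dimensional local ring $(T,\nn)$, concentrated in degrees $0,\ldots,d$. Put
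\[
\HH(X_\bullet)=H_0(\mathbf R\Gamma_\nn X_\bullet)=H_0(X_\bullet\otimes\check C^\bullet),
\]
where $\check C^\bullet$ is the \v Cech complex on any system of parameters. The maps $\check C^\bullet\to T$ and $X_\bullet\to X_d[d]$ induce homomorphisms
\[
\Bot:\HH(X_\bullet)\longrightarrow H_0(X_\bullet),\qquad \Top:\HH(X_\bullet)\longrightarrow H^d_\nn(X_d).
\]
These are natural in $X_\bullet$ and independent of the parameters. They are also unchanged by restriction of scalars along a module-finite extension of local rings.

\begin{lemma}\label{kernel}
We have $\lambda(\ker\Top)\le\sum_{s<d}\lambda(H^s_\nn(X_s))$.
\end{lemma}

\begin{proof}
Let $X_{\le s}$ be the subcomplex consisting of the terms of degree at most $s$. For each $s$ there is an exact sequence $\HH(X_{\le s-1})\to\HH(X_{\le s})\to H^s_\nn(X_s)$. For $s=d$ it shows that $\ker\Top$ is a quotient of $\HH(X_{\le d-1})$. The sequences for $s<d$ bound the length of that module.
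\end{proof}

For the rest of the section we fix a complex of free $A$-modules
\[
C_d\overset{\partial_d}\longrightarrow\cdots\longrightarrow C_1\overset{\partial_1}\longrightarrow C_0\overset{\partial_0}\longrightarrow C_{-1},
\]
an element $z\in\ker\partial_0$, and a gauge $\sigma$. We assume the following.
\begin{enumerate}
\item[(a)] After localizing at any prime $\fp\ne\mm$, the complex is exact at $C_0,\ldots,C_{d-1}$, and $\partial_1,\ldots,\partial_d$ have free cokernels.
\item[(b)] $\sigma_{\partial_s}\le\sigma$ for $1\le s\le d$.
\end{enumerate}
We write $C_\bullet$ for the part $C_d\to\cdots\to C_0$ of the complex.

\begin{lemma}\label{lift}
There is an integer $b\ge0$ with the following property. For every $q=p^e$ there is a class $\xi_q\in\HH(F^e(C_\bullet))$ such that $\Bot(\xi_q)$ is the class of $z^q$ and $\Top(\xi_q)$ is killed by $\fa_{dq+b}(\sigma)$.
\end{lemma}

\begin{proof}
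For $1\le s\le d$, let $r_s$ be the rank of $\partial_s$ and let $\fb_s=I_{r_s}(\partial_s)$, with $\fb_s=A$ if $r_s=0$. By (a), the ideal $\fb=\mm\fb_1\cdots\fb_d$ is $\mm$-primary. Let $\underline x=x_1,\ldots,x_d$ generate a minimal reduction of $\fb$.

If $r_s\ge1$, then $x_i$ is a combination of $r_s\times r_s$ minors of $\partial_s$ with coefficients in $\mm\prod_{s'\ne s}\fb_{s'}$. By Lemma~\ref{cramer}(1) and (b), there is a map $\psi_{s,i}:C_{s-1}\to C_s$ such that
\[
\partial_s\psi_{s,i}\partial_s=x_i\partial_s,
\]
and such that each of its entries has value at least $v(\fb)-\sigma(v)$ for all $v\in\cV$. If $r_s=0$, take $\psi_{s,i}=0$. Over the fraction field of $A$, every cycle $u$ of degree $s-1$ is a boundary, and therefore satisfies $\partial_s\psi_{s,i}u=x_iu$.

For each subset $S=\{i_1<\cdots<i_s\}$ of $\{1,\ldots,d\}$ we define an element $z_S\in C_s\otimes A_{x_{i_1}\cdots x_{i_s}}$, by induction on $s$. Put $z_\emptyset=z$, and for $s\ge1$ put
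\[
u_S=\sum_{l=1}^s(-1)^{l-1}z_{S\setminus\{i_l\}},\qquad z_S=x_{i_1}^{-1}\psi_{s,i_1}u_S .
\]
We claim that $\partial_sz_S=u_S$. It suffices to know that $u_S$ is a cycle. For $s=1$ we have $u_S=z$. For $s\ge2$, induction gives $\partial_{s-1}u_S=\sum_l(-1)^{l-1}u_{S\setminus\{i_l\}}=0$. This proves the claim.

Thus, with signs depending only on $|S|$, the elements $z_S$ form a cycle of degree zero in $C_\bullet\otimes\check C^\bullet(\underline x)$. Raising all coordinates to the $q$th power gives a cycle in $F^e(C_\bullet)\otimes\check C^\bullet(\underline x)$. Let $\xi_q$ be its class. Then $\Bot(\xi_q)$ is the class of $z^q$.

By induction, each coordinate of $z_S$ is a sum of fractions $g/\mu$. Here $\mu$ is a monomial of degree $|S|$ in $\underline x$, and $g\in A$ satisfies $v(g)\ge|S|(v(\fb)-\sigma(v))$ for all $v$. A fraction whose denominator omits some $x_i$ is zero in $H^d_\mm(A)$. So each coordinate of $\Top(\xi_q)$ is a sum of classes $[g^q/(x_1\cdots x_d)^q]$ with $v(g)\ge d(v(\fb)-\sigma(v))$ for all $v$.

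Choose $b_0$ with $\overline{(\underline x)^{j+b_0}}\subseteq(\underline x)^j$ for all $j$. Choose $b$ with $b\,\sigma(v)\ge b_0v(\fb)$ for all $v$. If $a\in\fa_{dq+b}(\sigma)$, then $v(ag^q)\ge(dq+b_0)v(\fb)$ for all $v$. Hence
\[
ag^q\in(\underline x)^{dq}\subseteq(x_1^q,\ldots,x_d^q),
\]
and $a$ kills $\Top(\xi_q)$.
\end{proof}

\begin{theorem}\label{key}
There is an absolute constant $d_0\ge3$ with the following property. Suppose that $d\ge d_0$, that \textup{(a)} and \textup{(b)} hold, and that $\tau$ is a gauge satisfying the two conditions below.
\begin{enumerate}
\item[(c)] If $v\in\cV$, $g\in V$ and $gz\in\partial_1(C_1\otimes V)$, then $v(g)\ge\tau(v)$.
\item[(d)] $\vol(\sigma)\le2^d\vol(\tau)$.
\end{enumerate}
Then $\rk C_s\ge\exp(\sqrt d/3)$ for some $s$ with $0\le s<d$.
\end{theorem}

\begin{proof}
Let $B=\max_{0\le s<d}\rk C_s$ and $L=8d$. Fix real numbers $0=a_1>\cdots>a_{d-1}=-L$, and put $P(x)=\prod_i(x-a_i)$. We first prove that
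\begin{equation}\label{integral}
B\int_{-L}^0|P(x)|\,dx\ \ge\ \int_0^1P(x)\,dx-\frac{(L+1)^d}{4^d\,d}.
\end{equation}

\emph{Step 1: the Noether normalization.} Let $\theta=\max(\tau,\sigma/8)$. By (d),
\begin{equation}\label{theta}
\vol(\theta)\le\vol(\tau)+8^{-d}\vol(\sigma)\le(1+4^{-d})\vol(\tau).
\end{equation}
Fix an integer $t\ge1$, and let $y_1,\ldots,y_d$ generate a minimal reduction of $\fa_t(\theta)$. Let $T=K[[y_1,\ldots,y_d]]\subseteq A$, with maximal ideal $\nn$. Then
\[
v(\nn A)\ge t\theta(v)\quad\text{for all }v\in\cV.
\]
The ring $A$ is a finitely generated torsion-free $T$-module of rank $\nu=\mult(\fa_t(\theta))$. So there are $T$-linear maps $\iota:T^\nu\to A$ and $\alpha:A\to T^\nu$, and a nonzero element $c\in T$, such that $\iota\alpha$ and $\alpha\iota$ are both multiplication by $c$. None of these choices depends on $q$.

Let $b$ be as in Lemma~\ref{lift}. For $q=p^e$ put
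\[
h=\lceil q/t\rceil,\qquad W=d+\lceil 8(dq+b)/t\rceil .
\]
Then $\nn^{W-d}\subseteq\fa_{dq+b}(\sigma)$, and $W/h\to L$ as $q\to\infty$. For large $q$ the integers $w_i=\lceil a_iW/L\rceil$ are distinct, with $w_1=0$ and $w_{d-1}=-W$. Choose a supernatural bundle with these roots, and let $\rho$, $\chi$, $N$ and $\epsilon$ be as in Lemma~\ref{test}.

We apply $\iota$ and $\alpha$ to free modules coordinate by coordinate. Let $X_\bullet$ be the complex of free $T$-modules with $X_s=(T^\nu)^{\rk C_s}$ for $0\le s\le d$ and with differentials $\alpha\,\partial_s^{[q]}\iota$. There are $T$-linear chain maps
\[
f:F^e(C_\bullet)\to X_\bullet,\quad f_s=c^{d-s}\alpha,\qquad\text{and}\qquad f':X_\bullet\to F^e(C_\bullet),\quad f'_s=c^s\iota .
\]
The composite $f'f$ is multiplication by $c^{d+1}$. Each $u\in N$ gives a chain map $X_\bullet\to X_\bullet\otimes_TN$ by tensoring with $u$. We may therefore define a $T$-linear map
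\[
\Theta:T^\nu\otimes_TN\longrightarrow\HH(X_\bullet\otimes_TN),\qquad \Theta(\eta\otimes u)=f(\iota(\eta)\xi_q)\otimes u .
\]
We will estimate the length of its image from both sides.

\emph{Step 2: the upper bound.} By Lemma~\ref{lift} and naturality, $\nn^{W-d}$ kills the element $\Top(f(\iota(\eta)\xi_q))$ of $X_d\otimes_TH^d_\nn(T)$. Lemma~\ref{test}(2) now shows that $\Top\circ\,\Theta=0$. By Lemmas~\ref{kernel} and~\ref{test}(1),
\begin{equation}\label{upper}
\lambda(\im\Theta)\le\nu B\sum_{j=-W}^0|\chi(j)|.
\end{equation}

\emph{Step 3: the lower bound.} Let $\fa=\fa_{tW+q}(\tau)$, and define
\[
\Psi:T^\nu\otimes_TN\longrightarrow A^\rho,\qquad\Psi(\eta\otimes u)=c^{d+1}\iota(\eta)\epsilon(u).
\]
We claim that $\Psi(\ker\Theta)\subseteq\fa A^\rho$.

Let $\omega\in\ker\Theta$ and $v\in\cV$. Let $g$ be one of the coordinates of $\Psi(\omega)$, and let $\epsilon':N\to\nn^W$ be the corresponding coordinate of $\epsilon$. The chain map
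\[
f'\otimes\epsilon':X_\bullet\otimes_TN\longrightarrow F^e(C_\bullet)\otimes_A\nn^WV
\]
takes $\Bot(\Theta(\omega))$ to the class of $z^q\otimes g$. This class is therefore zero. Writing $\nn^WV=g_0V$, we obtain
\[
(g/g_0)\,z^q\in\partial_1^{[q]}(C_1\otimes V).
\]
Frobenius is flat over $V$. So the annihilator of $z^q$ in $\coker(\partial_1^{[q]}\otimes V)$ is the $q$th Frobenius power of the annihilator of $z$ in $\coker(\partial_1\otimes V)$. By (c),
\[
v(g)\ge Wv(\nn A)+q\tau(v)\ge(tW+q)\tau(v).
\]
This proves the claim.

It follows that $\lambda(\im\Theta)$ is at least the length of the image of $\Psi$ in $(A/\fa)^\rho$. Since $\nn^{W+h}A\subseteq\fa$, that length is at least the length of the image of $\Psi$ in $(A/\nn^{W+h}A)^\rho$, minus $\rho\,\lambda(\fa/\nn^{W+h}A)$. The map $\alpha$ carries the latter image onto the direct sum of $\nu$ copies of the image of $c^{d+2}\epsilon(N)$ in $(T/\nn^{W+h})^\rho$. If $o$ is the order of $c^{d+2}$, then Lemma~\ref{test}(3) gives
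\begin{equation}\label{lower}
\lambda(\im\Theta)\ge\nu\sum_{0<j<h-o}\chi(j)-\rho\,\lambda(\fa/\nn^{W+h}A).
\end{equation}

\emph{Step 4: the limit.} Let $q\to\infty$ with $t$ fixed. Then $w_i/h\to a_i$, and
\[
\frac{\lambda(A/\nn^{W+h}A)}{h^d}\to\frac{\nu(L+1)^d}{d!},\qquad
\frac{\lambda(A/\fa)}{h^d}\to\frac{t^d\vol(\tau)(L+1)^d}{d!}.
\]
Combine \eqref{upper} and \eqref{lower}, and divide by $\nu\rho h^d/(d-1)!$. The rank $\rho$, which depends on $q$, cancels. The two sums become Riemann sums, and in the limit
\[
B\int_{-L}^0|P(x)|\,dx\ge\int_0^1P(x)\,dx-\frac{(L+1)^d}{d}\Bigl(1-\frac{t^d\vol(\tau)}{\nu}\Bigr).
\]
Now let $t\to\infty$. Then $\nu/t^d\to\vol(\theta)$. By \eqref{theta} we have $1-\vol(\tau)/\vol(\theta)\le4^{-d}$. This proves \eqref{integral}.

\emph{Step 5: the choice of roots.} Let $Q(u)=(u^2-1)U_{d-3}(u)$, where $U_{d-3}$ is the Chebyshev polynomial of the second kind. Then $Q$ has degree $d-1$ and leading coefficient $2^{d-3}$, and
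\[
Q(\cos\vartheta)=-\sin\vartheta\,\sin((d-2)\vartheta),\qquad Q(\cosh\vartheta)=\sinh\vartheta\,\sinh((d-2)\vartheta).
\]
So $Q$ has $d-1$ distinct roots in $[-1,1]$, including $\pm1$. It satisfies $|Q|\le1$ on $[-1,1]$, and it is increasing on $[1,\infty)$. We may therefore take
\[
P(x)=\kappa\,Q(1+2x/L),\qquad \kappa=4(L/4)^{d-1}.
\]
Since $L=8d$, we have
\[
\frac{(L+1)^d}{4^d\,d\,\kappa}=\frac12\Bigl(1+\frac1{8d}\Bigr)^d<1 .
\]
Dividing \eqref{integral} by $\kappa$ gives
\[
8dB+1\ge\int_0^1Q\Bigl(1+\frac{x}{4d}\Bigr)dx\ge\frac12\,Q\Bigl(1+\frac1{8d}\Bigr).
\]
If $\cosh\vartheta=1+1/(8d)$ with $\vartheta>0$, then $\vartheta=(1+O(1/d))/(2\sqrt d)$. So the right side is asymptotic to $\exp(\sqrt d/2)/(8\sqrt d)$. Hence $B\ge\exp(\sqrt d/3)$ once $d$ exceeds an absolute constant.
\end{proof}

\section{Resolutions with small Betti numbers}

We now apply Theorem~\ref{key} to the identity map of a segment of a complex. If the ranks are small, condition (d) has to fail. So each time the segment is lengthened by $d$ steps at both ends, the volume of its elementary divisors is multiplied by at least $2^d$. In a resolution these volumes are bounded in terms of a single map, and this limits the length. From now on $d_0$ is the constant of Theorem~\ref{key}.

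\begin{proposition}\label{growth}
Suppose that $d=\dim A\ge d_0$, let $k\ge0$, and let
\[
G_{kd}\overset{\phi_{kd}}\longrightarrow G_{kd-1}\longrightarrow\cdots\longrightarrow G_{-kd}\overset{\phi_{-kd}}\longrightarrow G_{-kd-1}
\]
be a complex of free $A$-modules of total rank less than $\exp(\sqrt d/6)$. Assume that each $\phi_j$ has entries in $\mm$ and rank $r_j\ge1$, and that $I_{r_j}(\phi_j)$ is $\mm$-primary. Assume also that $r_j+r_{j+1}=\rk G_j$ for $-kd\le j<kd$.

If $I$ is an $\mm$-primary ideal with $\sigma_{\phi_j}(v)\le v(I)$ for all $j$ and all $v\in\cV$, then
\[
\mult(I)\ge2^{kd}\mult(\mm).
\]
\end{proposition}

\begin{proof}
For $0\le l\le k$ consider the gauge $\tau_l=\max_{|j|\le ld}\sigma_{\phi_j}$. We have $\vol(\tau_0)\ge\mult(\mm)$ and $\vol(\tau_k)\le\mult(I)$. So it suffices to show that $\vol(\tau_{l+1})>2^d\vol(\tau_l)$ for $0\le l<k$.

Fix $l$, and put $a=-ld-1$ and $b=ld$. Let $G'$ be the part of the complex in degrees $a-d,\ldots,b$. Let $G''$ be the part in degrees $a,\ldots,b+d$. Put $C=\Hom_A(G',G'')$, so that $C_s=\bigoplus_j\Hom_A(G'_j,G''_{j+s})$. The identity maps of $G_a,\ldots,G_b$ form a chain map $G'\to G''$, that is, a cycle $z\in C_0$. We check conditions (a), (b) and (c) of Section~\ref{frobenius} with $\sigma=\tau_{l+1}$ and $\tau=\tau_l$.

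Let $v\in\cV$. A bounded free complex over $V$ is a direct sum of shifted copies of $V$ and of two-term complexes $V\overset{g}\to V$ with $g\ne0$. For $G'\otimes V$ and $G''\otimes V$, every $g$ that occurs has $v(g)\le\tau_{l+1}(v)$. By the rank hypothesis, the one-term summands occur only at the two ends of each complex.

It follows that $C\otimes V$ is a direct sum of complexes of two kinds. Those coming from two one-term summands are concentrated in degree $a-b$, $d$ or $b-a+2d$. None of these degrees lies between $0$ and $d-1$. On each of the others, multiplication by some $g$ with $v(g)\le\tau_{l+1}(v)$ is null-homotopic. So for $0\le s<d$, the module $H_s(C\otimes V)$ is killed by an element of value $\tau_{l+1}(v)$. It is therefore the torsion submodule of $\coker(\partial_{s+1}\otimes V)$, and (b) follows.

Let $\fp\ne\mm$ be a prime. Over $A_\fp$ the maps $\phi_j$ have free cokernels, and $G'$ and $G''$ are exact except at their ends. So the same decompositions exist over $A_\fp$, with every $g$ a unit. This gives (a).

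Suppose that $gz$ is a boundary in $C\otimes V$. For $a<j\le b$ there are then maps $h_j$ and $h_{j-1}$ with $g\cdot\mathrm{id}=\phi_{j+1}h_j+h_{j-1}\phi_j$ on $G_j\otimes V$. Composing with $\phi_j$ gives $g\phi_j=\phi_jh_{j-1}\phi_j$. By Lemma~\ref{cramer}(2), $v(g)\ge\tau_l(v)$. This is (c).

The rank of each $C_s$ is at most the square of the total rank of the given complex, so it is less than $\exp(\sqrt d/3)$. By Theorem~\ref{key}, condition (d) fails. That is, $\vol(\tau_{l+1})>2^d\vol(\tau_l)$.
\end{proof}

The next lemma records the standard consequences of exactness that we need.

\begin{lemma}\label{exact}
Let $R$ be a local ring or a standard graded algebra over a field. Let $(G_\bullet,\phi_\bullet)$ be a minimal free resolution of finite length $n\ge1$, and put $r_j=\beta_j-\beta_{j+1}+\beta_{j+2}-\cdots$. For $1\le i\le j\le n$ the following are true.
\begin{enumerate}
\item We have $r_j\ge1$ and $I_{r_j+1}(\phi_j)=0$. The ideal $I_{r_j}(\phi_j)$ has height at least $j$, and its radical contains $I_{r_i}(\phi_i)$.
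\item For each $r_i\times r_i$ minor $\Delta$ of $\phi_i$, there is a matrix $\psi$ over $R$ with $\phi_j\psi\phi_j=\Delta\phi_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The assertions about ideals of minors follow from the Buchsbaum--Eisenbud criterion \cite{BE}; see \cite[Theorem 20.9 and Corollary 20.12]{Ei}. Minimality gives $\phi_j\ne0$, so $r_j\ge1$.

(2) The case $j=i$ is Lemma~\ref{cramer}(1). Suppose that $\phi_j\psi\phi_j=\Delta\phi_j$. Then the image of $\Delta-\psi\phi_j$ lies in $\ker\phi_j=\im\phi_{j+1}$. So $\Delta-\psi\phi_j=\phi_{j+1}\psi'$ for some $\psi'$. Composing on the right with $\phi_{j+1}$ gives $\phi_{j+1}\psi'\phi_{j+1}=\Delta\phi_{j+1}$.
\end{proof}

\begin{corollary}\label{local}
Let $R$ be a local ring and let $(G_\bullet,\phi_\bullet)$ be a minimal free resolution of finite length $n$. Let $1\le i\le n$. Let $R\to A$ be a local homomorphism, with $A$ as in Section~\ref{background} of dimension $d\ge d_0$, such that $I=I_{r_i}(\phi_i)A$ is $\mm$-primary. If $k\ge0$, $i+2kd\le n$ and
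\[
\beta_{i-1}+\cdots+\beta_{i+2kd}<\exp(\sqrt d/6),
\]
then $\mult(I)\ge2^{kd}\mult(\mm)$.
\end{corollary}

\begin{proof}
Tensor the segment $G_{i+2kd}\to\cdots\to G_{i-1}$ with $A$ and renumber it. By Lemma~\ref{exact}(1), it is a complex as in Proposition~\ref{growth}. By Lemmas~\ref{exact}(2) and~\ref{cramer}(2), we have $\sigma_{\phi_j}(v)\le v(I)$ for all $j\ge i$ and all $v\in\cV$. The proposition now applies.
\end{proof}

The ideal $I_{r_i}(\phi_i)$ has height at least $i$, whatever the codimension of the module being resolved. So in the graded case a suitable ring $A$ always exists when $i\ge d$. For a graded resolution, let $\delta_j$ denote the largest degree of a nonzero entry of $\phi_j$.

\begin{theorem}\label{graded}
Let $R$ be a standard graded algebra over a field of any characteristic. Let $M$ be a finitely generated graded $R$-module with $\pd_RM=n<\infty$. Let $d$, $i$ and $k\ge0$ be integers with $d_0\le d\le i$ and $i+2kd\le n$. If
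\[
\beta_{i-1}+\cdots+\beta_{i+2kd}<\exp(\sqrt d/6),
\]
then $\beta_i\,\delta_i\ge2^k$.
\end{theorem}

\begin{proof}
We may assume that the ground field is infinite. For $i\le j\le n$, Lemma~\ref{exact}(1) gives $\dim R/I_{r_j}(\phi_j)\le\dim R-d$. Let $R'$ be the quotient of $R$ by $\dim R-d$ general linear forms. Then $R'$ and the images of the matrices $\phi_i,\ldots,\phi_n$ have the following properties.
\begin{itemize}
\item We have $\dim R'=d$, and each $R'/I_{r_j}(\phi_j)$ has finite length.
\item The matrices are homogeneous with entries of positive degree, and the entries of $\phi_i$ have degree at most $\delta_i$.
\item We have $\phi_j\phi_{j+1}=0$ and $I_{r_j+1}(\phi_j)=0$, and the finitely many matrix equations of Lemma~\ref{exact}(2) have solutions.
\end{itemize}

Suppose that the field has characteristic zero. The ring $R'$, the matrices and the solutions are defined over a finitely generated $\mathbb Z$-subalgebra of the field. By generic freeness, after inverting one element of this subalgebra, the models of $R'$ and of the rings $R'/I_{r_j}(\phi_j)$ are free over it. The equations then hold in the model. Specializing at a maximal ideal preserves them, and it preserves the Hilbert functions of these rings. So the listed properties hold over a field of positive characteristic. In all cases we may thus assume that the field is algebraically closed of characteristic $p>0$.

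Let $A$ be the completion, at the irrelevant ideal, of the quotient of $R'$ by a minimal prime of dimension $d$. The associated graded ring of $A$ is a domain, so $A$ is a ring as in Section~\ref{background}. Put $I=I_{r_i}(\phi_i)A$. By the listed properties and Lemma~\ref{cramer}(2), Proposition~\ref{growth} applies to the maps $\phi_i,\ldots,\phi_{i+2kd}$ over $A$. Hence $\mult(I)\ge2^{kd}\mult(\mm)$.

On the other hand, $I$ is $\mm$-primary and is generated by forms of degree at most $r_i\delta_i$. So it contains a system of parameters consisting of forms of degree $r_i\delta_i$. Hence $\mult(I)\le(r_i\delta_i)^d\mult(\mm)$. We conclude that $2^k\le r_i\delta_i\le\beta_i\delta_i$.
\end{proof}

\begin{corollary}\label{main}
There is an absolute constant $\gamma$ with the following property. Let $R$ and $M$ be as in Theorem~\ref{graded}, and let $0\le a<b\le n$. Put $\Lambda=\beta_a+\cdots+\beta_b$ and $D=\max\{\delta_{a+1},\ldots,\delta_b\}$. Then
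\[
b-a\le\gamma\,(\log\Lambda)^2\log(\Lambda D).
\]
\end{corollary}

\begin{proof}
Let $d$ be the least integer with $d\ge d_0$ and $d>36(\log\Lambda)^2$. Then $\Lambda<\exp(\sqrt d/6)$. Suppose that $b-a\ge d$, and put $i=a+d$ and $k=\lfloor(b-i)/(2d)\rfloor$. Theorem~\ref{graded} gives $2^k\le\Lambda D$. Therefore
\[
b-a<d(2k+3)\le d\,\bigl(2\log_2(\Lambda D)+3\bigr).
\]
The same bound for $b-a$ is obvious if $b-a<d$. Since $\Lambda\ge2$, the integer $d$ is at most an absolute constant times $(\log\Lambda)^2$. Likewise the last factor is at most an absolute constant times $\log(\Lambda D)$.
\end{proof}

\begin{corollary}\label{regularity}
Let $R$ be a standard graded algebra over a field. Let $M$ be a finitely generated graded module, generated in non-negative degrees, with $1\le n=\pd_RM<\infty$. Let $\beta$ be its total Betti number, and let $\reg M=\max\{l-j:\beta_{j,l}(M)\ne0\}$. Then
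\[
n\le\gamma\,(\log\beta)^2\log\bigl(\beta\,(\reg M+1)\bigr).
\]
In particular, the following are true.
\begin{enumerate}
\item $\beta\,(\reg M+1)\ge\exp\bigl((n/\gamma)^{1/3}\bigr)$.
\item If $n\ge2$ and $\beta\le n^a$, then $\displaystyle\reg M+1\ge n^{-a}\exp\Bigl(\frac{n}{\gamma a^2(\log n)^2}\Bigr)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The generators of $G_j$ have degrees between $j$ and $j+\reg M$. So $\delta_j\le\reg M+1$ for all $j$. The first inequality is Corollary~\ref{main} applied to the whole resolution. Statements (1) and (2) follow from it by bounding $\log\beta$.
\end{proof}

\begin{remark}
Corollary~\ref{main} also holds for phantom resolutions. Let $R$ be reduced of characteristic $p$. Let $G_\bullet$ be a finite graded free complex that is stably phantom acyclic, with nonzero maps whose entries have positive degree. By \cite[Theorem 9.8]{HH}, each $\phi_j$ has the expected rank $r_j$, and $I_{r_j}(\phi_j)$ has height at least $j$. Construct $A$ as in the proof of Theorem~\ref{graded}. Each of the relevant ideals $I_{r_j}(\phi_j)A$ contains a system of parameters of forms of degree $\Lambda D$, and such a system generates a reduction of $\mm^{\Lambda D}$. So Proposition~\ref{growth} applies with $I=\mm^{\Lambda D}$. It gives $2^k\le\Lambda D$, without any use of Lemma~\ref{exact}(2).
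\end{remark}

We end by showing that Corollary~\ref{regularity}(2) is close to optimal. The construction uses general sections, as does that of Bruns \cite{Br}. We only have to keep track of the degrees.

\begin{proposition}\label{example}
Let $R$ be a polynomial ring in $n\ge2$ variables over an infinite field. There is a graded $R$-module $M$, generated in degree zero, with $\pd_RM=n$, with all $\beta_j\le2n-2$, and with $\delta_j\le n^{n-j}$ for $1\le j\le n$. It satisfies $\beta\le2n^2$ and $\reg M\le n^n$.
\end{proposition}

\begin{proof}
We construct vector bundles $\cZ_j$ on $\mathbb P^{n-1}$ and integers $a_j$, by descending induction on $j$, such that $\cZ_j(-a_j)$ is globally generated. Let $c_j\ge0$ be the degree of $\cZ_j(-a_j)$ and let $\rho_j$ be its rank. Start with $\cZ_n=\cO$ and $a_n=0$.

Given $\cZ_j$, the bundle $\cZ_j^*(a_j+c_j)\cong\bigwedge^{\rho_j-1}(\cZ_j(-a_j))$ is globally generated. Put $a_{j-1}=a_j+c_j+1$. Then $\cZ_j^*(a_{j-1})$ is globally generated as well, so it is generated by $\rho_j+n-1$ general sections. Dualizing gives an exact sequence of vector bundles
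\[
0\longrightarrow\cZ_j\longrightarrow\cO(a_{j-1})^{\rho_j+n-1}\longrightarrow\cZ_{j-1}\longrightarrow0,
\]
which defines $\cZ_{j-1}$. Its rank is $\rho_{j-1}=n-1$, and $c_{j-1}=\rho_j(c_j+1)-c_j$. Thus $c_{j-1}+1\le n(c_j+1)$. Since $c_n=0$, we get $c_j+1\le n^{n-j}$.

Splice these sequences for $j=n,\ldots,1$, and take graded modules of sections. The result is a free complex $G_\bullet$ of length $n$, with $\rk G_n=1$, $\rk G_{n-1}=n$, and all other ranks equal to $2n-2$. Its homology in positive degrees has finite length, so it is acyclic by the acyclicity lemma \cite{PS}. The entries of $\phi_j$ have degree $c_j+1\ge1$, so it is minimal. Let $M$ be $H_0(G_\bullet)$, shifted so that it is generated in degree zero. Then $\reg M=c_1+\cdots+c_n\le n^n$.
\end{proof}

By Corollary~\ref{regularity}(2) and Proposition~\ref{example}, the least regularity of a module with projective dimension $n$ and $\beta\le2n^2$ is $\exp(n^{1+o(1)})$. At the other extreme, the Koszul complex has regularity zero and $\beta=2^n$. These two cases suggest a stronger inequality, which we have not been able to prove.

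\begin{question}\label{q3}
Is there an absolute constant $\gamma$ such that $\pd_RM\le\gamma\log\bigl(\beta\,(\reg M+1)\bigr)$ for all $R$ and $M$ as in Corollary~\ref{regularity}?
\end{question}

\end{document}
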